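\documentclass{amsart}

\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Reeb chords of Anosov flows with smooth splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

We prove Arnold's chord conjecture for Anosov Reeb flows with smooth stable and unstable bundles, in all dimensions at least five and with no hypothesis on the Legendrian. These flows include the geodesic flows of closed hyperbolic manifolds. The number of chords between any two closed Legendrians grows exponentially, at a rate no smaller than the topological entropy. For the geodesic flow of a negatively curved locally symmetric space of finite volume, we classify the closed Legendrians without chords: they are exactly the unit normal fields of closed horospheres.

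\tableofcontents

\section{Introduction}

Let $(Y,\lambda)$ be a manifold of dimension $2n-1$ with a contact form. By a {\em closed Legendrian} we mean a smooth immersion $\iota\colon\Lambda\to Y$ of a closed connected $(n-1)$-manifold with $\iota^*\lambda=0$. A {\em chord} from $\Lambda_0$ to $\Lambda_1$ of length $T>0$ is a Reeb trajectory $[0,T]\to Y$ that starts on $\Lambda_0$ and ends on $\Lambda_1$. Arnold's chord conjecture \cite{Arnold}, in its general form, asks for a chord from $\Lambda$ to itself whenever $Y$ is closed and $\Lambda$ is embedded.

In dimension three this is a theorem of Hutchings and Taubes \cite{HT}; see \cite{CHR} for results on infinitely many chords. In higher dimensions, it has been proved for boundaries of subcritical Weinstein domains \cite{Mohnke} and of Liouville domains with vanishing symplectic cohomology \cite{Zhou}. Recent work covers Brieskorn manifolds and many prequantization spaces \cite{Shelukhin}, and the cosphere bundles of tori and of products of spheres \cite{BC,GZ}. In an arbitrary cosphere bundle, the conjecture holds for Legendrians isotopic to the conormal of an embedded submanifold \cite{BCS}. None of these results applies to a general Legendrian in the cosphere bundle of a closed hyperbolic manifold of dimension $n\geq3$, even when the Reeb flow is the geodesic flow.

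We settle that case. Call a chord {\em transverse} if the linearized Reeb flow takes the tangent plane of a sheet of $\Lambda_0$ at the initial point to a plane that meets the tangent plane of a sheet of $\Lambda_1$ only in $0$. Denote by $N(T)$ the number of transverse chords from $\Lambda_0$ to $\Lambda_1$ of length at most $T$. An Anosov flow has {\em smooth splitting} if its stable and unstable bundles are $C^\infty$.

\begin{theorem}\label{T:Anosov}
Let $(Y,\lambda)$ be a closed connected contact manifold of dimension at least $5$, whose Reeb flow is Anosov with smooth splitting and has topological entropy $h_{\rm top}$. For any closed Legendrians $\Lambda_0,\Lambda_1$ in $Y$,
$$
\liminf_{T\to\infty}\frac1T\log N(T)\geq h_{\rm top}>0 .
$$
In particular, every closed Legendrian in $Y$ has infinitely many chords.
\end{theorem}

The same method gives a complete answer in the presence of cusps. Let $X$ be a symmetric space of dimension $n\geq2$ whose maximal sectional curvature is $-1$, that is, a real, complex or quaternionic hyperbolic space or the Cayley hyperbolic plane. Let $h$ be the exponential growth rate of the volume of balls in $X$. Let $Q=\Gamma\backslash X$ be a manifold quotient of finite volume. We identify its cosphere bundle with its unit tangent bundle $SQ$. The canonical contact form $\alpha$ has as Reeb field the generator $R$ of the geodesic flow $\phi_t$. The {\em stable leaves} of $\phi_t$ are the images in $SQ$ of the inward unit normal fields of horospheres in $X$, and the {\em unstable leaves} are the images of the outward ones. Each cusp of $Q$ gives a 1-parameter family of compact leaves of either type.

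\begin{theorem}\label{T:cusps}
Let $\Lambda_0,\Lambda_1$ be embedded closed Legendrians in $(SQ,\alpha)$.
\begin{enumerate}
\item If $\Lambda_0$ is a stable leaf or $\Lambda_1$ is an unstable leaf, then the chords from $\Lambda_0$ to $\Lambda_1$ have bounded length.
\item Otherwise, there is $a>0$ such that $N(T)\geq a\,e^{hT}$ for all large $T$.
\end{enumerate}
An embedded closed Legendrian has no chords if and only if it is a stable or an unstable leaf.
\end{theorem}

The exponent $h$ is optimal: for two fibers of $SQ\to Q$, the function $N(T)$ counts the points of a $\Gamma$-orbit in a ball. Both theorems will follow from a single statement, which covers the following two settings for a contact form $\lambda=\alpha+\beta$ on $SQ$.
\begin{enumerate}[(A)]
\item $Q$ is closed, $n\geq3$, and $\beta$ is a closed 1-form on $SQ$ with $1+\beta(R)>0$. Legendrians may be immersed.
\item $Q$ has finite volume, $\beta=0$, and Legendrians are embedded.
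\end{enumerate}
The Reeb field of $\lambda$ is $R/(1+\beta(R))$. Fix a point $o\in X$ and a primitive $\theta\colon SX\to\R$ of the lift of $\beta$, with $\theta=0$ in setting (B). For $\gamma\in\Gamma$, the difference $c(\gamma):=\theta\circ\gamma-\theta$ is a constant. Set
$$
\ell(\gamma):=d(o,\gamma o)+c(\gamma).
$$

\begin{theorem}\label{T:count}
Let $\Lambda_0,\Lambda_1$ be closed Legendrians in $(SQ,\lambda)$. In setting {\rm(B)}, assume that $\Lambda_0$ is not a stable leaf and that $\Lambda_1$ is not an unstable leaf. Then there is $K>0$ such that, for all $T$,
$$
N(T)\geq K^{-1}\,\#\{\gamma\in\Gamma\,|\,\ell(\gamma)\leq T-K\}-K .
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:Anosov}]
We use the classification of Benoist, Foulon and Labourie \cite{BFL}. It states that if the Reeb field $R_\lambda$ of a closed contact manifold of dimension at least $5$ is Anosov with smooth splitting, then there is a closed 1-form $\beta'$ with $1+\beta'(R_\lambda)>0$ and the following property: on a finite cover, the flow of $R_\lambda/(1+\beta'(R_\lambda))$ is smoothly conjugate to the geodesic flow of a closed locally symmetric space $Q$ of negative curvature.

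An invariant 1-form of an Anosov flow vanishes on the stable and unstable bundles, so the conjugacy takes $\lambda+\beta'$ to $\alpha$. The Legendrians lift to the cover, the entropy is unchanged, and each chord has boundedly many lifts. After rescaling $\lambda$, we may therefore assume that we are in setting (A).

A closed Reeb orbit of period $P$ lifts to an oriented geodesic in $X$ that passes within $\diam Q$ of $o$. The corresponding element $\gamma\in\Gamma$ determines the orbit, and it translates this geodesic by $P-c(\gamma)$. Hence $\ell(\gamma)\leq P+2\diam Q$. The flow is transitive since it is Anosov and preserves volume, so the number of closed orbits of period at most $P$ has exponential growth rate $h_{\rm top}>0$ \cite{Bowen}. Now apply Theorem \ref{T:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cusps}]
The number of $\gamma\in\Gamma$ with $d(o,\gamma o)\leq T$ is asymptotic to a positive multiple of $e^{hT}$ \cite{Margulis,EM}. Thus (2) follows from Theorem \ref{T:count}.

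Suppose that $\Lambda_0$ is the image of a stable leaf $W\subset SX$. Since $W\cong\R^{n-1}$ is not compact, it is preserved by some $\gamma\neq1$. The distance between the footpoints of $\phi_tv$ and $\phi_t\gamma v$ tends to $0$ as $t\to\infty$, uniformly for $v$ in a compact subset of $W$. So the injectivity radius of $Q$ tends to $0$ uniformly along $\phi_t\Lambda_0$, which therefore leaves every compact set. Together with the same argument in reverse time, this proves (1).

Finally, the flow permutes the stable leaves. If a compact one had a chord of length $T$, it would be invariant under $\phi_T$ and would have arbitrarily long chords, contradicting (1). The same holds for unstable leaves. Every other embedded closed Legendrian has chords by (2).
\end{proof}

The proof of Theorem \ref{T:count} uses the {\em Gauss maps} of a Legendrian, which send a lifted point to the two endpoints in $\partial X$ of its geodesic. If both maps have a regular point, then chords are produced by the north--south dynamics of $\Gamma$, as in the classical construction of closed geodesics. The main issue is to exclude Legendrians whose forward Gauss map is singular everywhere. We show that such a Legendrian is ruled by complete affine subspaces of stable leaves, by the argument that Chern--Lashof and Hartman--Nirenberg used for developable hypersurfaces \cite{CL,HN}. It therefore contains the envelope of a family of horospheres. Far along a ruling, this envelope looks like a single horosphere, and compactness then forces the Legendrian to contain an entire stable leaf.

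\begin{remark}[Relation to common perpendiculars]
Theorem \ref{T:count} applies to the components of the unit normal bundle of a closed immersed submanifold of positive codimension. If $Q$ is closed and $n\geq3$, it gives at least $a\,e^{hT}$ geodesic arcs of length at most $T$ that are orthogonal to the submanifold at both ends, for large $T$. For locally convex subsets of negatively curved manifolds, Parkkonen and Paulin \cite{PP} have obtained precise asymptotics. There, convexity makes the Gauss map injective on each lift.
\end{remark}

\begin{remark}[The role of the contact condition]
Hyperbolicity and a smooth splitting are not enough by themselves. Given a hyperbolic matrix $A\in SL_2(\Z)$, the map $(q,p)\mapsto(Aq,(A^{T})^{-1}p)$ is an Anosov symplectomorphism of $(T^2\times T^2,dp\wedge dq)$. If $p_0$ is not periodic, then the Lagrangian $T^2\times\{p_0\}$ is disjoint from all of its iterates. It is nowhere transverse to the stable foliation, which is the behavior that we rule out for Legendrians.
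\end{remark}

\begin{remark}[Scope]
Our results allow every closed Legendrian, but they concern particular contact forms. We do not prove the chord conjecture for arbitrary contact forms on $SQ$, nor for metrics of variable negative curvature. The smoothness of the splitting is what allows us to apply Lemma \ref{L:rulings}.
\end{remark}

In Section \ref{S:coordinates}, we identify $SX$ with the 1-jet space of $\partial X$. Section \ref{S:rulings} is about Legendrians in a 1-jet space whose projection is everywhere singular. In Section \ref{S:Gauss}, we find regular points of the Gauss maps. In Section \ref{S:chords}, we construct and count chords.

\section{Contact coordinates at infinity}\label{S:coordinates}

\subsection{Busemann functions}

We refer to \cite{Eberlein} for standard facts about $X$. Let $\pi\colon SX\to X$ be the projection, and let $v^\pm\in\partial X$ be the forward and backward endpoints of the geodesic through $v\in SX$. We give $\partial X$ the smooth structure and the round metric of the unit sphere at $o$. Isometries act smoothly on $\partial X$, and $v\mapsto(\pi v,v^+)$ is a diffeomorphism $SX\to X\times\partial X$. The Busemann function
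$$
b(x,\xi):=\lim_{y\to\xi}\big(d(x,y)-d(o,y)\big)
$$
is smooth on $X\times\partial X$, and $-\nabla_xb$ is the unit vector at $x$ that points to $\xi$. For every isometry $g$,
\begin{equation}\label{cocycle}
b(gx,g\xi)=b(x,\xi)+b(go,g\xi).
\end{equation}

If a triangle in $X$ has sides $l_1,l_2$ meeting at an angle $\vartheta$, and third side $l_3$, then comparison with the hyperbolic plane gives $\sin(\vartheta/2)\leq e^{-(l_1+l_2-l_3)/2}$. Sending one vertex to $\xi$, we get for $x\neq o$
\begin{equation}\label{angles}
\sin\frac{\angle_o(x,\xi)}2\leq e^{-(d(o,x)-b(x,\xi))/2},\qquad
\sin\frac{\angle_x(o,\xi)}2\leq e^{-(d(o,x)+b(x,\xi))/2}.
\end{equation}

From now on we are in setting (A) or (B). Fix $\epsilon\in(0,1]$ with $1+\beta(R)\geq\epsilon$, and let $\kappa:=1-\epsilon<1$.

\begin{lemma}\label{L:theta}
The oscillation of $\theta$ on the fibers of $\pi$ is bounded, and
$$
|\theta(v)|\leq\kappa\,d(o,\pi v)+O(1).
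$$
\end{lemma}
\begin{proof}
We may assume that we are in setting (A). The form $\beta$ is bounded and the fibers are connected and isometric to each other, which gives the first claim. Let $w$ be the unit vector at $o$ that points to $\pi v$, and let $t=d(o,\pi v)$. Since $\beta(R)\geq-\kappa$,
$$
\theta(\phi_tw)\geq\theta(w)-\kappa t,\qquad \theta(-w)\geq\theta(-\phi_tw)-\kappa t.
$$
The vectors $\pm\phi_tw$ lie in the same fiber as $v$, so the second claim follows.
\end{proof}

\subsection{The unit tangent bundle as a 1-jet space}

Write points of $J^1\partial X=T^*\partial X\times\R$ as $(\xi,p,z)$, and define
\begin{align*}
\Phi\colon SX&\to J^1\partial X\\
v&\mapsto\big(v^+,\ d_\xi b(\pi v,v^+),\ b(\pi v,v^+)-\theta(v)\big).
\end{align*}
This is the analogue in $X$ of the classical hodograph transform. We also write $p(v)$ and $z(v)$ for the last two components.

\begin{lemma}\label{L:Phi}
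The map $\Phi$ is a diffeomorphism with $\Phi^*(dz-p\,d\xi)=-\lambda$. Along the geodesic flow, $\xi$ and $p$ are constant and $z$ decreases at rate at least $\epsilon$.
\end{lemma}
\begin{proof}
We have $\Phi^*(dz-p\,d\xi)=d_xb-d\theta=-\alpha-\beta$. Hence $\Phi$ is a local diffeomorphism, and it takes the Reeb field of $\lambda$ to $-\partial_z$. This gives the statement about the flow. In particular, each flow line maps bijectively to a line $\{(\xi,p)\}\times\R$. The flow lines with forward endpoint $\xi$ are parametrized by a horosphere $H$ centered at $\xi$. It remains to show that the map
$$
P\colon H\to T_\xi^*\partial X,\qquad P(x)=d_\xi b(x,\xi),
$$
which is a local diffeomorphism, is bijective.

We take $H$ to pass through $o$. The unipotent radical $U$ of the stabilizer of $\xi$ is connected and acts simply transitively on $H$. Differentiating \eqref{cocycle} in $\xi$ gives
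$$
P(gx)=P(x)\circ(dg_\xi)^{-1}+P(go)\qquad\text{for }g\in U.
$$
So $P$ is the orbit map of an affine action of $U$ on $T_\xi^*\partial X$. The linear part of this action is unipotent, being dual to a quotient of the adjoint representation. By the Chevalley--Rosenlicht theorem, the orbits of a connected Lie group acting by unipotent transformations on a real vector space are closed \cite[Theorem 3.1.4]{CG}. We apply this to the associated linear action on $T_\xi^*\partial X\oplus\R$. The image of $P$ is then both open and closed, so the action is transitive, with discrete stabilizers. Thus $P$ is a connected covering of a vector space, and it is bijective.
\end{proof}

\begin{definition}
A {\em stable leaf} in $SX$ is a set of the form $\Phi^{-1}(T^*_\xi\partial X\times\{z\})$.
\end{definition}

These leaves are diffeomorphic to $\R^{n-1}$. When $\beta=0$ they are the inward normal fields of horospheres, as in the Introduction. By \eqref{cocycle},
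$$
z(\gamma v)=z(v)+b(\gamma o,\gamma v^+)-c(\gamma),
$$
so $\Gamma$ permutes the stable leaves, and they descend to a smooth foliation of $SQ$.

\section{Ruled Legendrians}\label{S:rulings}

Let $B$ be a manifold of dimension $m$. Given a submanifold $C\subset B$ and a smooth function $f\colon C\to\R$, let
$$
\cN(C,f):=\{(\xi,p,z)\in J^1B\,|\,\xi\in C,\ z=f(\xi),\ p|_{T_\xi C}=d_\xi f\}.
$$
This is a Legendrian submanifold. Its fiber $A$ over a point $\xi\in C$ is an affine space of dimension $m-\dim C$.

In any chart of $B$ around $\xi$, the tangent plane $T_a\cN(C,f)$ depends real-analytically on $a\in A$. Indeed, it is constant in a chart in which $C$ is linear, and a change of charts induces a map of 1-jets whose derivative over $\xi$ is polynomial in $p$.

The next lemma is a Legendrian form of the completeness of rulings in \cite{CL,HN}.

\begin{lemma}\label{L:rulings}
Let $j\colon L\to J^1B$ be a proper Legendrian immersion, let $g\colon L\to B$ be its projection, and let $r$ be the maximal rank of $dg$. Then $j(L)$ contains $\cN(C,f)$, for some non-empty $r$-dimensional submanifold $C\subset B$ and some smooth $f\colon C\to\R$.
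\end{lemma}
\begin{proof}
Suppose that $dg$ has rank $r$ at $y\in L$. The rank is then constant near $y$. So $y$ has a neighborhood $O$, embedded by $j$, on which $g$ is a submersion with connected fibers onto an $r$-dimensional submanifold $C$. The Legendrian condition $dz=p\circ dg$ implies that $z=f\circ g$ on $O$ for a smooth function $f$, and that $p|_{TC}=df$. Thus $j(O)$ is contained in $\cN(C,f)$, and it is open there since the dimensions agree.

Fix one such pair $(C,f)$, write $\cN=\cN(C,f)$, and let $A$ be the fiber of $\cN$ over any $\xi\in C$. Call $a\in A$ {\em good} if there are an open set $O\subset L$ embedded by $j$ and a neighborhood $V$ of $a$ in $A$, such that $j(O)$ contains $V$ and is tangent to $\cN$ along $V$. The good points form a non-empty open subset of $A$. It suffices to show that this subset is closed.

Let $a_i\to a$ be good points, with corresponding sets $O_i$ and $V_i$, and let $y_i\in O_i$ map to $a_i$. By properness we may assume that $y_i\to y$. Then $j(y)=a$ and $dj(T_yL)=T_a\cN$, so $dg$ has rank $r$ at $y$. By the first paragraph, $j$ embeds a neighborhood $O'$ of $y$ as an open subset of some $\cN'=\cN(C',f')$ with $\dim C'=r$.

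For large $i$ we have $y_i\in O'$. Hence $\cN'$ contains a neighborhood of $a_i$ in $A$, and it is tangent to $\cN$ along that neighborhood. The fiber of $\cN'$ over $\xi$ is an affine space of the same dimension as $A$, so it equals $A$. By analyticity, $\cN'$ is tangent to $\cN$ along all of $A$. Therefore $a$ is good, with $V=A\cap j(O')$.
\end{proof}

\section{Gauss maps of closed Legendrians}\label{S:Gauss}

Given a closed Legendrian $\Lambda$ in $(SQ,\lambda)$, let $\tilde\Lambda\to\Lambda$ be the pullback of the covering $SX\to SQ$. It comes with a proper $\Gamma$-equivariant Legendrian immersion $\tilde\iota\colon\tilde\Lambda\to SX$. The image $Z:=\tilde\iota(\tilde\Lambda)$ is closed and $\Gamma$-invariant, and $\Gamma$ acts cocompactly on it.

\begin{definition}
The {\em Gauss maps} $g^\pm\colon\tilde\Lambda\to\partial X$ are given by $g^\pm(y)=\tilde\iota(y)^\pm$. A {\em regular point} of $g^\pm$ is a point where $g^\pm$ is a local diffeomorphism.
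\end{definition}

\begin{proposition}\label{P:leaf}
If $g^+$ has no regular point, then $Z$ contains a stable leaf.
\end{proposition}
\begin{proof}
By Lemmas \ref{L:Phi} and \ref{L:rulings}, $Z$ contains $\Phi^{-1}\cN(C,f)$ for a submanifold $C\subset\partial X$ of positive codimension. Pick a compact disk $D\subset C$ of the same dimension as $C$, and a point $\xi_0$ in its interior relative to $C$. (If $\dim C=0$, then $D=\{\xi_0\}$.) Consider the 1-Lipschitz function on $X$ given by
$$
u(x):=\min_{\xi\in D}\big(b(x,\xi)-f(\xi)\big).
$$
Say that a unit vector $v$ at $x$ is {\em minimizing} if $v^+$ lies in $D$ and realizes this minimum. For such a vector, set
$$
\tau(v):=u(x)-\theta(v)=z(v)-f(v^+).
$$
If $v$ is minimizing and $v^+$ is in the interior of $D$, then $p(v)|_{TC}=df$. In that case, Lemma \ref{L:Phi} shows that
\begin{equation}\label{near}
\phi_tv\in Z\quad\text{for some $t$ with }|t|\leq|\tau(v)|/\epsilon .
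\end{equation}

{\em Step 1: minimizing vectors far from $o$.} Let $v_j$ be minimizing vectors at points $x_j$ with $d(o,x_j)\to\infty$. Since $f$ is bounded on $D$, we have $b(x_j,v_j^+)=u(x_j)+O(1)$. As $\kappa<1$, the inequalities \eqref{angles} give the implications
\begin{align}
u(x_j)\leq\kappa\,d(o,x_j)+O(1)&\ \Longrightarrow\ \angle_o(x_j,v_j^+)\to0,\label{from o}\\
u(x_j)\geq-\kappa\,d(o,x_j)-O(1)&\ \Longrightarrow\ \angle_{x_j}(o,v_j^+)\to0.\label{from x}
\end{align}

{\em Step 2: a sequence that stays near $Z$.} Let $\bar\theta(x)$ be the minimum of $\theta$ on the fiber over $x$. By Lemma \ref{L:theta}, the continuous function $u-\bar\theta$ tends to $-\infty$ along the ray from $o$ to $\xi_0$. Along a ray from $o$ to a point $\eta\notin D$, it is eventually positive: otherwise \eqref{from o} would give points of $D$ that converge to $\eta$.

Since $D$ has empty interior in $\partial X$, there are such points $\eta$ arbitrarily close to $\xi_0$. So $u-\bar\theta$ takes both signs on each of the connected sets
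$$
\{x\in X\,|\,d(o,x)>j,\ \angle_o(x,\xi_0)<1/j\}.
$$
We obtain points $x_j\to\xi_0$ with $u(x_j)=\bar\theta(x_j)$. By Lemma \ref{L:theta}, they satisfy the hypotheses of both \eqref{from o} and \eqref{from x}.

Pick minimizing vectors $v_j$ at $x_j$. The numbers $\tau(v_j)=\bar\theta(x_j)-\theta(v_j)$ are bounded, and $v_j^+\to\xi_0$ by \eqref{from o}. By \eqref{near}, the $v_j$ stay at bounded distance from $Z$. After passing to a subsequence, there are therefore $\gamma_j\in\Gamma$ such that
$$
\gamma_jv_j\to v\in SX\qquad\text{and}\qquad\tau(v_j)\to\tau_0\in\R.
$$
By \eqref{from x}, we also have $\gamma_jo\to v^+$.

{\em Step 3: the limit.} We claim that $Z$ contains every vector $w$ with
$$
w^+=v^+\qquad\text{and}\qquad z(w)=z(v)-\tau_0.
$$
These vectors form a stable leaf, so the claim implies the proposition.

The points $x_j':=\gamma_j^{-1}\pi w$ are at bounded distance from the $x_j$. Hence they converge to $\xi_0$, and they also satisfy the hypotheses of \eqref{from o} and \eqref{from x}. Let $w_j$ be a minimizing vector at $x_j'$. By \eqref{from o}, $w_j^+\to\xi_0$. By \eqref{from x}, the angle at $\pi w$ between $\gamma_jw_j$ and the direction of $\gamma_jo$ tends to $0$. Since $\gamma_jo\to w^+$, it follows that $\gamma_jw_j\to w$.

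The definition of $u$ as a minimum gives
$$
b(x_j',w_j^+)-b(x_j,w_j^+)\ \leq\ u(x_j')-u(x_j)\ \leq\ b(x_j',v_j^+)-b(x_j,v_j^+).
$$
By \eqref{cocycle}, the outer terms do not change if $\gamma_j$ is applied to all of their arguments. So both converge to $b(\pi w,v^+)-b(\pi v,v^+)$. Similarly,
$$
\theta(w_j)-\theta(v_j)=\theta(\gamma_jw_j)-\theta(\gamma_jv_j)\to\theta(w)-\theta(v).
$$
Therefore $\tau(w_j)\to\tau_0+z(w)-z(v)=0$. By \eqref{near}, there are $t_j\to0$ with $\phi_{t_j}\gamma_jw_j\in Z$. Since $Z$ is closed, $w\in Z$.
\end{proof}

\begin{corollary}\label{C:regular}
In setting {\rm(A)}, both Gauss maps of a closed Legendrian have regular points. In setting {\rm(B)}, $g^+$ has a regular point unless $\Lambda$ is a stable leaf, and $g^-$ has a regular point unless $\Lambda$ is an unstable leaf.
\end{corollary}
\begin{proof}
Suppose that $g^+$ has no regular point, and let $W\subset Z$ be a stable leaf, with forward endpoint $\xi$.

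In setting (B), $Z$ is a submanifold of the same dimension as $W$. So $W$ is open and closed in $Z$, and it is a connected component. Since $\Lambda$ is connected, it is the image of $W$.

In setting (A), we first check that $W$ injects into $SQ$. If not, then $\gamma W=W$ for some $\gamma\neq1$. This element fixes $\xi$ and preserves the function $z$ on the set of vectors that point to $\xi$. Since $Q$ is closed, $\gamma$ translates an axis by a positive distance, and $\xi$ is an endpoint of this axis. But $z$ is strictly monotone along the axis oriented towards $\xi$, a contradiction.

The image of $W$ is thus a non-compact leaf of a foliation of the compact manifold $SQ$. It meets some foliation box in infinitely many plaques, so its $(n-1)$-dimensional Hausdorff measure is infinite. This is impossible, because it is contained in $\iota(\Lambda)$.

For $g^-$, use the flip $\sigma(v)=-v$, which exchanges $v^+$ and $v^-$. It takes Legendrians of $\alpha+\beta$ to Legendrians of $\alpha-\sigma^*\beta$. The latter form belongs to the same setting, since $-(\sigma^*\beta)(R)=\beta(R)\circ\sigma$.
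\end{proof}

\section{Construction of chords}\label{S:chords}

For an isometry $\gamma$ with $\gamma o\neq o$, let $\gamma_\pm\in\partial X$ be the endpoint of the ray from $o$ through $\gamma^{\pm1}o$. Denote by $B(\xi,\rho)$ the open ball of radius $\rho$ around $\xi$ in $\partial X$. We need the following standard form of north--south dynamics.

\begin{lemma}\label{L:NS}
Let $\rho,\delta>0$. If $d(o,\gamma o)$ is large enough, then $\gamma$ maps the complement of $B(\gamma_-,\rho)$ into $B(\gamma_+,\rho)$, and $\|d\gamma\|\leq\delta$ on that complement.
\end{lemma}
\begin{proof}
By the Cartan decomposition, $\gamma=ka_tk'$, where $k$ and $k'$ fix $o$, and $a_t$ is the transvection by $t=d(o,\gamma o)$ along a fixed geodesic through $o$. The maps $k,k'$ act isometrically on $\partial X$. The complement of the repelling fixed point of $a_t$ is identified with the Lie algebra of its horospherical group. There $a_t$ acts by a diagonal linear map with entries $e^{-t}$ or $e^{-2t}$. So $a_t$ converges to the constant map at its attracting fixed point, in $C^1$ on compact subsets.
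\end{proof}

\begin{proof}[Proof of Theorem \ref{T:count}]
By Corollary \ref{C:regular}, the map $g^+$ of $\Lambda_0$ and the map $g^-$ of $\Lambda_1$ have regular points. In each case, the images of the regular points form a non-empty open $\Gamma$-invariant subset of $\partial X$. A lattice acts minimally on $\partial X$, so this subset is all of $\partial X$.

Every point of $\partial X$ is therefore the center of a small closed ball $B_0$ on which $g^+$ has a smooth local inverse. Let $s_0\colon B_0\to SX$ be the resulting parametrization of a sheet of $\tilde\Lambda_0$. In the same way, we get closed balls $B_1$ and parametrizations $s_1\colon B_1\to SX$ of sheets of $\tilde\Lambda_1$. We have
$$
s_0(\xi)^+=\xi,\qquad s_1(\eta)^-=\eta,
$$
and we set
$$
\psi_0(\xi):=s_0(\xi)^-,\qquad\psi_1(\eta):=s_1(\eta)^+.
$$
The two endpoints of a geodesic are distinct, so after shrinking the balls we have $\psi_i(B_i)\cap B_i=\emptyset$.

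By compactness, we can fix $\rho>0$ and, for each $i\in\{0,1\}$, finitely many pairs $(B_i,s_i)$ such that every ball of radius $\rho$ lies in one of the $B_i$. Let $E\subset SX$ be the compact union of the images of all these maps $s_i$. Choose $M$ so that $\|d\psi_i\|\leq M$ for all of them and $d(o,\pi v)\leq M$ for all $v\in E$.

{\em Existence.} Let $\gamma\in\Gamma$ have $d(o,\gamma o)$ so large that Lemma \ref{L:NS} applies to $\gamma$ and $\gamma^{-1}$, with $\delta=1/(2M)$. Choose balls $B_0\supset B(\gamma_+,\rho)$ and $B_1\supset B(\gamma_-,\rho)$ from our finite collections. Then
$$
\gamma^{-1}\psi_0(B_0)\subset B(\gamma_-,\rho),\qquad\gamma\psi_1(B_1)\subset B(\gamma_+,\rho).
$$
So the map
$$
F:=\gamma\circ\psi_1\circ\gamma^{-1}\circ\psi_0\colon B_0\to B_0
$$
is well defined, and $\|dF\|\leq1/4$. By Brouwer's theorem it has a fixed point $\xi$. Let $\eta:=\gamma^{-1}\psi_0(\xi)$. The vectors $s_0(\xi)$ and $\gamma s_1(\eta)$ both have backward endpoint $\psi_0(\xi)$ and forward endpoint $\xi$. Hence
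$$
\gamma s_1(\eta)=\phi_ts_0(\xi)
$$
for some $t\in\R$, and $|t|$ differs from $d(o,\gamma o)$ by at most $2M$.

If $t\leq0$, then $b(\gamma o,\psi_0(\xi))\leq-d(o,\gamma o)+4M$. For large $d(o,\gamma o)$, the first inequality in \eqref{angles} would then place $\psi_0(\xi)$ in $B(\gamma_+,\rho)\subset B_0$, which is impossible. So for all but finitely many $\gamma$ we have $t>0$, and this orbit segment projects to a chord from $\Lambda_0$ to $\Lambda_1$. Its length is the integral of $\lambda$ along it, namely
$$
t+\theta(\gamma s_1(\eta))-\theta(s_0(\xi))=t+c(\gamma)+\theta(s_1(\eta))-\theta(s_0(\xi))=\ell(\gamma)+O(1).
$$

{\em Transversality.} Suppose that the linearized Reeb flow takes $ds_0(\dot\xi)$ to $d\gamma\,ds_1(\dot\eta)$. The two endpoint maps are invariant under the Reeb flow, so
$$
\dot\xi=d\gamma\,d\psi_1(\dot\eta),\qquad d\psi_0(\dot\xi)=d\gamma(\dot\eta).
$$
Thus $\dot\xi=dF(\dot\xi)$, which forces $\dot\xi=0$. The chord is transverse.

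{\em Multiplicity.} Let $k$ be the number of $\gamma'\in\Gamma$ with $\gamma'E\cap E\neq\emptyset$, which is finite. A chord has at most $k$ lifts that start in $E$, and the endpoint of each lift lies in $\gamma E$ for at most $k$ elements $\gamma$. So each chord arises from at most $k^2$ elements of $\Gamma$.

We have assigned to all but finitely many $\gamma\in\Gamma$ a transverse chord of length $\ell(\gamma)+O(1)$, and this assignment is at most $k^2$-to-one. The theorem follows.
\end{proof}

\end{document}
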